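\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CV}{\mathcal V}
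\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\be}{\mathbf e}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Joint ergodicity from equidistribution alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that integer sequences that are jointly ergodic for ergodic rotations are jointly ergodic for all systems of commuting ergodic transformations. This removes the seminorm hypothesis from the global form of the joint ergodicity criterion of Frantzikinakis and answers a question of his. Nothing is assumed about the growth or regularity of the sequences. The proof turns a hypothetical counterexample into a linear relation in a measurable family of countable abelian groups, and then excludes this relation using the absolute values of a finitely generated field.
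\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $T_1,\dots,T_\ell$ be commuting measure preserving transformations of a probability space $(X,\mu)$, and let $a_1,\dots,a_\ell\colon\N\to\Z$. Ever since Furstenberg's proof of Szemer\'edi's theorem \cite{Fu77}, averages of the form
\begin{equation}\label{E:avg}
\E_{n\in[N]}\,T_1^{a_1(n)}f_1\cdots T_\ell^{a_\ell(n)}f_\ell
\end{equation}
have been used to find patterns in dense sets of integers. This article determines for which sequences they always have the simplest possible limit. The terminology goes back to \cite{BB84}, and we use it as in \cite{Ku26}.

\begin{definition}
The sequences $a_1,\dots,a_\ell\colon\N\to\Z$ are
\begin{enumerate}[(i)]
\item \emph{jointly ergodic for} $(X,\mu,T_1,\dots,T_\ell)$, if the averages \eqref{E:avg} converge in $L^2(\mu)$ to $\prod_j\int f_j\,d\mu$ for all $f_1,\dots,f_\ell\in L^\infty(\mu)$;
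\item \emph{jointly ergodic}, if this holds whenever each of $T_1,\dots,T_\ell$ is ergodic;
\item \emph{good for equidistribution}, if every non-zero $(t_1,\dots,t_\ell)\in\T^\ell$ satisfies
\begin{equation}\label{E:equi}
\lim_{N\to\infty}\E_{n\in[N]}\,e(a_1(n)t_1+\dots+a_\ell(n)t_\ell)=0.
\end{equation}
\end{enumerate}
\end{definition}

Rotations show that (ii) implies (iii). For a single transformation, Frantzikinakis \cite[Theorem~1.1]{Fr23} proved the converse under the additional hypothesis that a Gowers--Host--Kra seminorm controls the averages. His criterion was carried over to certain ring actions in \cite{BM22} and to commuting transformations in \cite{FK25}. It underlies the recent results on polynomial and Hardy field iterates in \cite{DKKST,FK25,Ts23}. In these applications much of the work goes into the seminorm hypothesis. It is checked by repeated differencing, which is effective mainly for sequences that resemble polynomials.

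Frantzikinakis asked in \cite[Problem~1]{Fr23} whether the seminorm hypothesis can be dropped. The same question for commuting transformations is Problem~1 of the survey \cite{Ku26}. To our knowledge, a positive answer was available only for $\ell=1$ or for special systems. These include nilsystems \cite{Fr23,FK25}, weakly mixing transformations with singular spectrum (by Host's theorem \cite{Ho91}), and mixing transformations (by the recent solution of Rokhlin's multiple mixing problem in the preprint \cite{OAI26}). In Theorem~\ref{T:main} we give a positive answer in general.

Here is the difficulty. For a weakly mixing system, \eqref{E:equi} and the spectral theorem show that the joinings arising as limits of \eqref{E:avg} are pairwise independent. Whether pairwise independence forces independence in zero entropy is a well known problem of del Junco and Rudolph \cite{dJR87}. We do not solve that problem. We use instead that \eqref{E:equi} applies to all systems at once, and in particular to the relative products built from a counterexample.

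Our argument has several precedents. The plan of taking a failure of least order, extracting countable abelian groups of unimodular functions from operator identities, and reaching a contradiction in those groups is also the plan of \cite{OAI26}. That paper works with multiscale arrays, sated extensions, and entropy; we use neither these tools nor its results. Steps~2 and~5 below are modelled on the group configuration and on the quasi-endomorphisms of one-based groups in model theory \cite{HP87,Pi96}. Step~6 is in the spirit of \cite{MS80}, and the use of absolute values in Step~7 is familiar from the mixing theory of algebraic actions \cite{Sc95}. The final deduction combines the primitive extensions of \cite{FuK78} with Berg's quasi-disjointness \cite{Be71,MRR}.

\subsection{Definitions and notation}
We let $[N]:=\{1,\dots,N\}$, $\T:=\R/\Z$, and $e(t):=e^{2\pi it}$, and we write $\E_{n\in A}$ for the average over a finite set $A$. A \emph{system} is a standard probability space with finitely many commuting invertible measure preserving transformations. We write $Tf:=f\circ T$. A \emph{factor} is a sub-$\sigma$-algebra invariant under all the transformations, and $\CI(T_i,T_j,\dots)$ is the factor of sets fixed by those listed. The notation $\CA\perp_{\CY}\CA'$ means that $\CA$ and $\CA'$ are conditionally independent given $\CY$. Null sets are ignored throughout.

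A \emph{scheme} on $\Z^k$ is a sequence $(\nu_N)$ of probability measures on $\Z^k$. It is \emph{equidistributed} if $\E_{n\sim\nu_N}e(n\cdot t)\to0$ for every non-zero $t\in\T^k$. Marginals and products of equidistributed schemes are equidistributed. Condition \eqref{E:equi} says that the laws of $(a_1(n),\dots,a_\ell(n))$, $n\in[N]$, form an equidistributed scheme. By the spectral theorem, the mean ergodic theorem holds along every equidistributed scheme, for every unitary representation of $\Z^k$.

\subsection{Joint ergodicity of general sequences}
Our main result is the following.

\begin{theorem}\label{T:main}
For sequences $a_1,\dots,a_\ell\colon\N\to\Z$ the following are equivalent:
\begin{enumerate}[(i)]
\item They are jointly ergodic.
\item They are jointly ergodic for every ergodic system with $T_1=\dots=T_\ell$.
\item They are good for equidistribution.
\end{enumerate}
\end{theorem}

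\begin{remarks}
$\bullet$ The proof works for every equidistributed scheme. So the same statement holds for weighted averages and for averages along F\o lner sequences.

$\bullet$ The analogous statement for actions of a general countable abelian group is false. Let $\K$ be the algebraic closure of $\F_2$, and let $\K^\times$ act on the dual of $(\K,+)$. This action is ergodic. By the estimate for Jacobi sums, the pairs $(x,1+x)$ with $x\in\F_{2^{N!}}\setminus\{0,1\}$ satisfy the analogue of \eqref{E:equi}. But if $f$ is the evaluation at $1$, then $T^xf\cdot T^{1+x}f=f$ for all such $x$, although $\int f=0$.
\end{remarks}

For one transformation no ergodicity is needed, and we get multiple recurrence.

\begin{corollary}\label{C:rec}
Let $a_1,\dots,a_\ell$ be good for equidistribution and let $(X,\mu,T)$ be a system. Then the averages \eqref{E:avg} with $T_1=\dots=T_\ell=T$ converge in $L^2(\mu)$ to $\prod_j\E(f_j|\CI(T))$. In particular, every measurable set $A$ satisfies
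$$
\lim_{N\to\infty}\E_{n\in[N]}\,\mu(A\cap T^{-a_1(n)}A\cap\dots\cap T^{-a_\ell(n)}A)\ge\mu(A)^{\ell+1}.
$$
\end{corollary}

Now fix a system and assume \eqref{E:equi} only on its spectrum. Then some further hypothesis is necessary, as observed after \cite[Theorem~1.1]{Fr23}. We show that control by the maximal distal factor $\cD(T)$ is enough.

\begin{theorem}\label{T:local}
Let $(X,\mu,T_1,\dots,T_\ell)$ be a system with every $T_j$ ergodic. Sequences $a_1,\dots,a_\ell$ are jointly ergodic for it if and only if both of the following hold:
\begin{enumerate}[(i)]
\item Equation \eqref{E:equi} holds for every non-zero $t$ such that each $e(t_j)$ is an eigenvalue of $T_j$.
\item The averages \eqref{E:avg} tend to $0$ in $L^2(\mu)$ whenever, for some $m$, we have $\E(f_m|\cD(T_m))=0$ and $f_{m+1},\dots,f_\ell$ are eigenfunctions.
\end{enumerate}
\end{theorem}

\begin{remark}
The Host--Kra factors are distal \cite{HK05}, so this contains \cite[Theorem~1.1]{Fr23}. Its proof rests on Lemma~\ref{L:Berg} alone and involves no degree lowering.
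\end{remark}

\subsection{Weakly mixing extensions}
Most of the article is devoted to the next result, which has no ergodicity assumption.

\begin{theorem}\label{T:rel}
Let $(\nu_N)$ be an equidistributed scheme on $\Z^\ell$. Let $\CY$ be a factor of a system $(X,\mu,T_1,\dots,T_\ell)$ over which every $T_j$ is relatively weakly mixing. Then for all $f_0,\dots,f_\ell\in L^\infty(\mu)$,
$$
\lim_{N\to\infty}\E_{n\sim\nu_N}\Big\|\E\Big(f_0\prod_{j=1}^\ell T_j^{n_j}f_j\,\Big|\,\CY\Big)-\E(f_0|\CY)\prod_{j=1}^\ell T_j^{n_j}\E(f_j|\CY)\Big\|_{L^2(\mu)}=0.
$$
\end{theorem}

\subsection{Joint ergodicity of special sequences}
The collections below are shown to be good for equidistribution in the proof of \cite[Theorem~1.10]{Fr23}, where joint ergodicity is deduced for nilsystems. Theorem~\ref{T:main} therefore settles \cite[Problem~2]{Fr23}.

\begin{corollary}
Each of the following collections is jointly ergodic:
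\begin{enumerate}[(i)]
\item $\lfloor n^{(\log n)^{c_j}}\rfloor$, $j\in[\ell]$, for distinct $c_1,\dots,c_\ell\in(0,1/2)$;
\item $\lfloor p_j(n)\sin n\rfloor$, $j\in[\ell]$, for $p_j\in\Z[t]$ with $1,p_1,\dots,p_\ell$ linearly independent;
\item $\lfloor n^r\sin(jn)\rfloor$, $j\in[\ell]$, for $r\in\N$.
\end{enumerate}
\end{corollary}

\subsection{Open problems}
We have not removed the seminorm hypothesis from two related criteria, \cite[Theorem~2.1]{FK25} and \cite[Theorem~1.6]{Fr23}.

\begin{problem}
Let $a_1,\dots,a_\ell$ be good for equidistribution. Do the averages \eqref{E:avg} converge to $\prod_j\E(f_j|\CI(T_j))$ for all commuting, not necessarily ergodic, $T_1,\dots,T_\ell$?
\end{problem}

\begin{problem}
Suppose that \eqref{E:equi} is only known when some $t_j$ is irrational. Is the rational Kronecker factor characteristic for the averages \eqref{E:avg}?
\end{problem}

\section{Preparation for the main result}\label{S:prep}

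In Sections~\ref{S:prep}--\ref{S:lin} we fix $k\ge2$ and $d\in\{k-1,k\}$. Systems have $d$ transformations, which generate an action $(T^g)$ of $G:=\Z^d$ with $T_i=T^{\be_i}$. If $d=k-1$, we let $\be_k:=0$ and $T_k:=\id$. A system is \emph{ergodic} if the action of $G$ is. The scheme $(\nu_N)$ is an equidistributed scheme on $\Z^k$.

\subsection{Compact and weakly mixing extensions}
Let $T$ be a single transformation and $\CY\subset\CA$ be factors. Then $\CA$ is \emph{compact} over $\CY$ if $L^2(\CA)$ is the closed span of invariant finitely generated $L^\infty(\CY)$-modules. It is \emph{weakly mixing} over $\CY$ if
$$
\lim_{H\to\infty}\E_{h\in[H]}\norm{\E(T^hf\cdot f'|\CY)}_2^2=0\quad\text{for all }f,f'\in L^\infty(\CA)\text{ with }\E(f|\CY)=0.
$$
Equivalently, all invariant functions of the relative square of $\CA$ over $\CY$ are $\CY$-measurable. We use the following facts from the Furstenberg--Zimmer theory \cite{Fu77,Zi76}, \cite[Chapter~6]{Fu81}; see \cite{EHK24} for a treatment without ergodicity.
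\begin{enumerate}[(F1)]
\item There is a largest factor that is compact over $\CY$. It is invariant under every transformation that commutes with $T$ and preserves $\CY$. It equals $\CY$ exactly when the system is weakly mixing over $\CY$.
\item If $\CA$ is weakly mixing and $\CA'$ is compact over $\CY$, then $\CA\perp_\CY\CA'$.
\item Let $\CY'\supset\CY$. If $\CA$ is compact over $\CY$, then $\CA\vee\CY'$ is compact over $\CY'$. If $\CA$ is weakly mixing over $\CY$ and $\CA\perp_\CY\CY'$, then $\CA\vee\CY'$ is weakly mixing over $\CY'$.
\item Both properties pass from $\CA$ to factors between $\CY$ and $\CA$. A composition of weakly mixing extensions is weakly mixing.
\item Let $T$ be ergodic and $\CA$ be compact over $\CY$. Then $L^2(\CA)\ominus L^2(\CY)$ is generated, as a closed $L^\infty(\CY)$-module, by the components of \emph{frames}. A frame is a bounded vector-valued function $u$ with $\E(u|\CY)=0$, whose components are orthonormal relative to $\CY$, and such that $Tu=Au$ for a $\CY$-measurable unitary matrix $A$.
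\end{enumerate}

\begin{definition}
A factor $\CY$ is \emph{closed} if the system is weakly mixing over $\CY$ for each of $T_1,\dots,T_d$.
\end{definition}

Start from any factor $\CY$ and adjoin, transfinitely, the largest extension that is compact for one of $T_1,\dots,T_d$. The process ends at a closed factor $\ol\CY$. By (F1) and (F3), this is the smallest closed factor containing $\CY$. Applying (F2) and (F3) along the tower gives
\begin{equation}\label{E:disj}
\CA\text{ is weakly mixing over }\CY\text{ for }T_1,\dots,T_d\quad\Longrightarrow\quad\CA\perp_\CY\ol\CY.
\end{equation}

\begin{lemma}\label{L:clos}
If $\CA,\CA'\supset\CY$ are factors and $\CA\perp_\CY\CA'$, then $\ol\CA\perp_{\ol\CY}\ol{\CA'}$.
\end{lemma}

\begin{proof}
Let $\CY_1$ be the closure of $\CY$ computed inside $\CA$. Then $\CA\perp_{\CY_1}\CY_1\vee\CA'$, so by (F3) the factor $\CA\vee\CA'$ is weakly mixing over $\CY_1\vee\CA'$. Since $\CY_1\subset\ol\CY\subset\ol{\CA'}$, the closure of $\CY_1\vee\CA'$ is $\ol{\CA'}$. By \eqref{E:disj}, for $f\in L^\infty(\CA)$ we have
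$$
\E(f|\ol{\CA'})=\E(f|\CY_1\vee\CA')=\E(f|\CY_1).
$$
Hence $\CA\vee\ol\CY\perp_{\ol\CY}\ol{\CA'}$. Now repeat the argument for this pair, with the roles exchanged.
\end{proof}

The next lemma is a form of quasi-disjointness \cite{Be71,MRR}.

\begin{lemma}\label{L:Berg}
Let $(X,\mu,T)$ be ergodic, let $\CY$ contain its Kronecker factor $\CK$, and let $\CA$ be compact over $\CY$. Consider a joining of $X$ with an arbitrary system $(W,\CW)$. If $\CY$ is independent of $\CW$ in this joining, then so is $\CA$.
\end{lemma}

\begin{proof}
Let $u$ be a frame and let $v:=\E(u|\CY\vee\CW)$, computed in the joining. It suffices to show that $v=0$. We have $Tv=Av$. Since $\CY$ and $\CW$ are independent, $v$ is also a function on $X\times W$ with the product measure. There the scalar product $\langle u,v\rangle$ is invariant, and hence $\CK\otimes\CW$-measurable. Its conditional expectation on $\CY\otimes\CW$ is $0$, so it vanishes. By orthonormality, its $L^2$ norm equals that of $v$.
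\end{proof}

\subsection{Limit systems}
Fix a non-principal ultrafilter on $\N$, and let $\Lim_n$ denote the limit of $\E_{n\sim\nu_N}$ along it. To prove that a bounded average converges, it suffices to identify this limit for every ultrafilter. For a system $X$ let
$$
\Lambda(f_1,\dots,f_k):=\Lim_n\int\prod_{i=1}^kT_i^{n_i}f_i\,d\mu=\int f_1\otimes\dots\otimes f_k\,d\lambda.
$$
This defines the \emph{limit joining} $\lambda$ on $X^k$. It is invariant under the diagonal action of $G$, and its definition makes sense for any scheme.

We also need limits of functions of $n$ and of a point $b$ in a system $(B,\beta)$. Take a countable family of measurable maps $F$ from $\Z^k\times B$ to compact metric spaces, closed under the shifts $F\mapsto F(\cdot,T^g\cdot)$. Their joint laws under $\nu_N\times\beta$ converge along the ultrafilter to a shift invariant measure on the product of the target spaces. We call this system $\Omega(B)$, and we call its coordinate indexed by $F$ the \emph{limit} of $F$. Limits respect continuous operations. In particular, the limit of a set is an event, and Boolean operations are respected. Enlarging the family only replaces $\Omega(B)$ by an extension, and we do so without comment.

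We always include the maps $\mathbf 1_A(T_i^{n_i}b)$ for $A$ in a countable generating algebra. Their limits define factor maps $z_1,\dots,z_k\colon\Omega(B)\to B$. By approximation in $L^1(\beta)$, the limit of $f(T_i^{n_i}b)$ is $f(z_i)$ for every $f\in L^\infty(\beta)$. The mean ergodic theorem gives
\begin{equation}\label{E:pair}
\E(f(z_j)\,|\,z_i)=\E(f|\CI(T_i,T_j))(z_i),\qquad i\ne j.
\end{equation}
An extension $B'\to B$ gives an extension $\Omega(B')\to\Omega(B)$, with maps $z_i'$ to $B'$, and
\begin{equation}\label{E:base}
\text{the law of the point of }\Omega(B)\text{ given }z_i'\text{ is its law given }z_i.
\end{equation}
Indeed, $\int F(n,b)f(T_i^{n_i}b')\,d\beta'$ does not change if $f$ is replaced by $\E(f|B)$.

\subsection{Bundles of countable groups}
A \emph{bundle} over a system $(B,\beta)$ is a standard Borel space $M$ with a Borel map onto $B$ whose fibers $M_b$ are countable abelian groups, with Borel operations. It comes with a Borel action of $G$ by isomorphisms $T^g\colon M_b\to M_{T^gb}$. Integrating counting measure against $\beta$ gives an invariant $\sigma$-finite measure on $M$. By the Lusin--Novikov theorem, countably many Borel sections cover $M$. For a section $\xi$ we let
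$$
(T^g\xi)(b):=T^{-g}(\xi(T^gb))\in M_b.
$$
Sub-bundles are $G$-invariant, and morphisms are equivariant fiberwise homomorphisms. The pull-back of $M$ under a factor map $s\colon B'\to B$ is denoted by $s^*M$, or simply by $M$.

For $i\le d$, let $\Fin_i(M)$ be the essential union of the $T_i$-invariant subsets of $M$ of finite measure. The number of points of such a set in a fiber is a $T_i$-invariant function. So it suffices to take sets with fibers of bounded size, and the fiberwise difference of two of these is again one. Thus $\Fin_i(M)$ is a sub-bundle.

\begin{definition}
A bundle $M$ is \emph{weakly mixing} if $\Fin_i(M)=0$ for all $i\le d$. It is \emph{distal} if it is exhausted by a countable transfinite tower of sub-bundles in which each successive quotient $Q$ equals $\Fin_i(Q)$ for some $i\le d$. A sub-bundle $S\subset M$ is \emph{closed} if $M/S$ is weakly mixing, and \emph{dense} if $M/S$ is distal.
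\end{definition}

By the mean ergodic theorem in $L^2(M\setminus0)$, a bundle is weakly mixing if and only if all sections $\xi,\eta$ satisfy
\begin{equation}\label{E:wm}
\lim_{H\to\infty}\E_{h\in[H]}\,\beta\{T_i^h\xi=\eta\ne0\}=0,\qquad i\le d.
\end{equation}

\begin{lemma}\label{L:tors}
\begin{enumerate}[(i)]
\item Sub-bundles, quotients, extensions, countable increasing unions, and pull-backs of distal bundles are distal.
\item Sub-bundles, finite direct sums, and pull-backs of weakly mixing bundles are weakly mixing.
\item A morphism from a distal bundle to a weakly mixing one is zero.
\item Every sub-bundle $S\subset M$ is dense in a closed sub-bundle $\ol S\subset M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Fin_i(S)=S\cap\Fin_i(M)$, and morphisms map $\Fin_i$ into $\Fin_i$. Also, $\Fin_i$ commutes with pull-backs. Indeed, invariant sets of finite measure pull back to such sets. Conversely, the conditional expectation on $M$ of the indicator of such a set in $s^*M$ is invariant and integrable, so it is supported in $\Fin_i(M)$. These three observations give (i)--(iii). For (iv), repeatedly adjoin a non-zero $\Fin_i$ of the current quotient. By $\sigma$-finiteness this stops at a countable ordinal.
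\end{proof}

Given sections $\xi_1,\dots,\xi_k$, let $E(\xi_1,\dots,\xi_k)\subset\Omega(B)$ be the limit of the set
$$
\{(n,b)\colon T_1^{n_1}\xi_1(b)+\dots+T_k^{n_k}\xi_k(b)=0\}.
$$
Two tuples of sections give the same event on the part of $\Omega(B)$ where their values at $z_1,\dots,z_k$ agree. So, using a countable invariant group of sections that covers $M$, we can define $L(M)\subset z_1^*M\oplus\dots\oplus z_k^*M$ by
$$
(\xi_1(z_1\omega),\dots,\xi_k(z_k\omega))\in L(M)_\omega\iff\omega\in E(\xi_1,\dots,\xi_k).
$$
We call $L(M)$ the \emph{bundle of relations}. It is a sub-bundle, because relations can be subtracted and shifted before passing to the limit. For the same reason, a morphism $M\to M'$ maps $L(M)$ into $L(M')$, and relations remain relations under pull-back. For $S\subset M$ we have an exact sequence
\begin{equation}\label{E:exact}
0\to L(S)\to L(M)\to L(M/S).
\end{equation}

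\section{From correlations to linear relations}

\subsection{Goal}
We prove the following statement by induction on $k\ge2$.

\smallskip
$(P_k)$ \emph{Let $d\in\{k-1,k\}$ and let $(\nu_N)$ be equidistributed. Let $\CY$ be a closed factor of a system, and let $f_1,\dots,f_k$ be bounded, with $\E(f_j|\CY)=0$ for some $j$. Then}
\begin{equation}\label{E:Pk}
\lim_{N\to\infty}\E_{n\sim\nu_N}\Big\|\E\Big(\prod_{i=1}^kT_i^{n_i}f_i\,\Big|\,\CY\Big)\Big\|_2^2=0.
\end{equation}

By multilinearity, Theorem~\ref{T:rel} is the case $k=\ell+1$, $d=\ell$; for this, add to the scheme an independent coordinate that is uniform on $[N]$.

With $F_i:=f_i\otimes\ol{f_i}$, the squared norm in \eqref{E:Pk} is the integral of $\prod_iT_i^{n_i}F_i$ over the relative square $X\times_\CY X$. For $k=2$ the limit is the integral of $\E(F_1|\CI(T_1,T_2))\,\E(F_2|\CI(T_1,T_2))$. This vanishes, because $\CI(T_1,T_2)\subset\CY$ in the relative square. So $(P_2)$ holds.

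\emph{Until the end of Section~\ref{S:lin} we assume that $k\ge3$ and that $(P_{k-1})$ holds.}

\subsection{Proof strategy}
In Step~1 we show that the projection on a closed factor can be moved from any argument of $\Lambda$ to any other. With three arguments available, this turns a correlation between two closed factors into a common factor. In Step~2 we use this to find, in a relative square, a factor that is independent of both coordinates. The model to keep in mind is the difference $x-x'$ on the square of a compact abelian group. In Step~3 we recover the characters of this group. A failure of $(P_k)$ thus gives a weakly mixing bundle with a non-zero relation.

Section~\ref{S:lin} shows that no such bundle exists. The action on a bundle is a cocycle, and we cannot expect to make it constant. In Steps~4--6 we reduce instead to a cocycle $\phi$ with values in a finitely generated abelian group. The relation then becomes an equation $\sum_i\phi_{n_i\be_i}(b)q_i=0$ in a field. For every absolute value, two of its terms have to be comparable to the largest one. In Step~7 we deduce from this that the bundle has finite orbits.

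\subsection{Step 1} (Moving projections)

\begin{lemma}\label{L:move}
Let $\CC$ be a closed factor, let $P:=\E(\cdot|\CC)$, and let $f_1,\dots,f_k$ be bounded.
\begin{enumerate}[(i)]
\item For every $j$, the difference
$$
\E\Big(T_j^{n_j}Pf_j\cdot\prod_{i\ne j}T_i^{n_i}f_i\,\Big|\,\CC\Big)-\prod_{i=1}^kT_i^{n_i}Pf_i
$$
tends to $0$ in $L^2(\nu_N\times\mu)$. In particular, $\Lambda(f_1,\dots,Pf_j,\dots,f_k)=\Lambda(Pf_1,\dots,Pf_k)$.
\item If $\CC'$ is also closed, $f_1\in L^\infty(\CC')$, and $f_2\in L^\infty(\CC)$, then
$$
\Lambda(f_1,\dots,f_k)=\Lambda(\E(f_1|\CC\cap\CC'),f_2,\dots,f_k).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the $j$-th factor out of the conditional expectation and apply $(P_{k-1})$ to the rest. For (ii), let $P':=\E(\cdot|\CC')$. By (i), we can move the projections in $(PP')^mf_1$ one at a time, sending each $P$ to the second argument and each $P'$ to the third. Hence, for $m\in\N$,
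$$
\Lambda((PP')^mf_1,f_2,f_3,\dots)=\Lambda(f_1,Pf_2,P'f_3,\dots)=\Lambda(P'f_1,Pf_2,f_3,\dots)=\Lambda(f_1,\dots,f_k).
$$
By von Neumann's theorem on alternating projections, $(PP')^mf_1\to\E(f_1|\CC\cap\CC')$ in $L^2$.
\end{proof}

\subsection{Step 2} (A factor independent of both coordinates)

\begin{proposition}\label{P:conf}
Suppose that $(P_k)$ fails. Then, for a suitable ultrafilter, there are a system $V$, a closed factor $\CB$ of $V$, and a closed factor $\CC\supset\CB$ of $W:=V\times_\CB V$ such that:
\begin{enumerate}[(i)]
\item $\CC\perp_\CB\CV_1$ and $\CC\perp_\CB\CV_2$, where $\CV_1,\CV_2$ are the two coordinate factors;
\item $\Lambda(f_1,\dots,f_k)\ne0$ for some $f_1,\dots,f_k\in L^\infty(\CC)$ with $\E(f_1|\CB)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pass to the relative square of a counterexample and choose the ultrafilter. We get a system $X$, a closed factor $\CY$, and functions with $\Lambda(h_1,\dots,h_k)\ne0$ and $\E(h_j|\CY)=0$ for some $j$. By Lemma~\ref{L:move}(i), subtracting $\E(h_2|\CY)$ from $h_2$ does not change this value. So we can assume that $\E(h_2|\CY)=0$, and also that $|h_i|\le1$ for all $i$.

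Let $V:=(X^k,\lambda)$, with coordinate factors $\CX_1,\dots,\CX_k$. Let $\CF$ be the join of the $k$ copies of $\CY$. Testing against products of $\CY$-measurable functions and using Lemma~\ref{L:move}(i), we get for every $j$ that
\begin{equation}\label{E:k-1}
\E\Big(\prod_{i\ne j}f_i(x_i)\,\Big|\,\CF\Big)=\prod_{i\ne j}\E(f_i|\CY)(x_i).
\end{equation}
Consider the closed factors
$$
\cD:=\ol\CF,\qquad\CA:=\ol{\CX_1\vee\CF},\qquad\CA':=\ol{\CX_2\vee\CF},\qquad\CB:=\ol{\CX_3\vee\dots\vee\CX_k\vee\CF}.
$$
By \eqref{E:k-1} and Lemma~\ref{L:clos}, the factors $\CA,\CA',\CB$ are pairwise independent over $\cD$. By \eqref{E:k-1} and (F3), the factor $\CX_2\vee\CF$ is weakly mixing over $\CF$. So \eqref{E:disj} gives
\begin{equation}\label{E:h2}
\E(h_2(x_2)|\CB)=\E(h_2(x_2)|\cD)=\E(h_2(x_2)|\CF)=0.
\end{equation}

In $W=V\times_\CB V$, subscripts $1,2$ indicate the copy of $V$ to which a factor belongs. By (F3) and (F4), closed factors of either copy are closed in $W$. Let
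$$
\CC_0:=\ol{\CA_1\vee\CA_2}\,\cap\,\ol{\CA_1'\vee\CA_2'},\qquad\CC:=\ol{\CC_0\vee\CB}.
$$

We prove (i). Since $\CA\perp_\cD\CB$, we have $\CA_2\perp_\cD\CV_1$, and so $\CA_1\vee\CA_2\perp_{\CA_1}\CV_1$. By Lemma~\ref{L:clos}, for $f\in L^\infty(\CC_0)$ the function $\E(f|\CV_1)$ is $\CA_1$-measurable. In the same way it is $\CA_1'$-measurable. As $\CA_1\cap\CA_1'=\cD$, we get
\begin{equation}\label{E:C0}
\CC_0\perp_\cD\CV_1.
\end{equation}
Hence $\CC_0\vee\CB\perp_\CB\CV_1$, and Lemma~\ref{L:clos} gives $\CC\perp_\CB\CV_1$. The case of $\CV_2$ is symmetric.

We prove (ii). Write points of $W$ as $(x,x')$ and let
$$
g_1:=\ol{h_2(x_2)}\,h_2(x_2'),\qquad g_i:=h_i(x_1)\,\ol{h_i(x_1')}\quad(2\le i\le k).
$$
On $X$, let $F_n:=T_1^{-n_1}\prod_{i\ge2}T_i^{n_i}h_i$ and $u:=\E_\lambda(\prod_{i\ge2}h_i(x_i)\,|\,x_1)$. Then $u\ne0$, because $\int h_1u\,d\mu\ne0$. The function $\prod_{i\ge3}\ol{h_i(x_i)}$ is $\CB$-measurable and bounded by $1$, so
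$$
\int_W\prod_{i=1}^kT_i^{n_i}g_i=\norm{\E\big(F_n(x_1)\ol{h_2(x_2)}\,\big|\,\CB\big)}_2^2\ge\Big|\int F_n(x_1)\prod_{i\ge2}\ol{h_i(x_i)}\,d\lambda\Big|^2=\Big|\int F_n\,\ol u\,d\mu\Big|^2.
$$
Moreover, $\Lim_n\int F_n\ol u\,d\mu=\Lambda(\ol u,h_2,\dots,h_k)=\norm u_2^2$. Hence $\Lambda(g_1,\dots,g_k)\ge\norm u_2^4>0$.

Let $f_1:=\E(g_1|\CC_0)$ and $f_i:=\E(g_i|\CC)$ for $i\ge2$. Parts (ii) and (i) of Lemma~\ref{L:move} give $\Lambda(f_1,\dots,f_k)=\Lambda(g_1,\dots,g_k)\ne0$. Finally, $\E(g_1|\CB)=0$ by \eqref{E:h2}. Since $\cD\subset\CC_0$, equation \eqref{E:C0} gives $\E(f_1|\CB)=\E(f_1|\cD)=\E(g_1|\cD)=0$.
\end{proof}

\subsection{Step 3} (Finding the characters)
We call a function of the form $u\otimes v$ a \emph{product function}. The next lemma rests on the standard argument showing that the centroid of a trilinear form is commutative.

\begin{lemma}\label{L:Hilb}
Let $\lambda$ be a coupling of standard probability spaces $Z_1,\dots,Z_k$ in which any $k-1$ coordinates are independent. For $f_i\in L^2(Z_i\times Z_i)$ let
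$$
\tau_2(f_1,\dots,f_k):=\int f_1\otimes\dots\otimes f_k\,d(\lambda\times\lambda).
$$
Let $P_i$ be conditional expectation operators on $L^2(Z_i\times Z_i)$ such that the form $\tau_2(f_1,\dots,P_if_i,\dots,f_k)$ does not depend on $i$. Suppose that $\tau_2(f_1,\dots,f_k)\ne0$ for some $f_i$ in the range of $P_i$, with $\int f_1=0$. Then $\tau_2(\chi_1,\dots,\chi_k)\ne0$ for some product functions $\chi_i$ in the range of $P_i$, with $\chi_1$ non-constant.
\end{lemma}

\begin{proof}
Let $\tau$ be the form defined in the same way by $\lambda$. By independence and the Cauchy--Schwarz inequality, $\tau$ and $\tau_2$ are bounded by the product of the $L^2$ norms. Let $H_i\subset L^2(Z_i)$ be the closed span of the vectors representing the functionals obtained by fixing all arguments of $\tau$ but the $i$-th. The corresponding space for $\tau_2$ is $H_i\otimes H_i$, and by hypothesis $P_i$ preserves it.

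It suffices to show that $H_i\otimes H_i$ has an orthonormal basis of product functions that are eigenvectors of $P_i$. Indeed, we then expand the projections of the $f_i$ in these bases and choose a non-zero term. We treat $i=1$, and write $H:=H_1$ and $P:=P_1|_{H\otimes H}$. For $v,v'\in H$, define the \emph{slice} $P_{v,v'}\colon H\to H$ by
$$
\langle P_{v,v'}u,u'\rangle=\langle P(u\otimes v),u'\otimes v'\rangle.
$$

We first show that slices commute. Suppose that $v'$ represents $\tau(\cdot,v_2,\dots,v_k)$, and let $S:=P_{v,v'}$. Then
$$
\tau(Su,u_2,\dots,u_k)=\tau_2(P(u\otimes v),u_2\otimes v_2,\dots,u_k\otimes v_k).
$$
Move the projection to the $j$-th argument, where $j\ge2$, and integrate out the second copy of $\lambda$. The result has the form $\tau(u,u_2,\dots,S_ju_j,\dots,u_k)$ for a bounded operator $S_j$ on $L^2(Z_j)$. For two such slices $S,S'$ we get
$$
\tau(SS'u,u_2,u_3,\dots)=\tau(u,S_2u_2,S_3'u_3,\dots)=\tau(S'Su,u_2,u_3,\dots),
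$$
so $SS'=S'S$ on $H$. By linearity and continuity in $v'$, all slices commute. Since $P_{v,v'}^*=P_{v',v}$, they are normal.

Next we diagonalize them. For fixed $u_3,\dots,u_k$, define $A\colon L^2(Z_1)\to L^2(Z_2)$ by $\int u_2\cdot Au=\tau(u,u_2,\dots,u_k)$. As $x_1$ and $x_2$ are independent, $A$ is a Hilbert--Schmidt operator with kernel $\E(\prod_{i\ge3}u_i(x_i)\,|\,x_1,x_2)$. Let the operators $A_m$ come from a dense sequence of tuples of unit vectors, and let $D:=\sum_m2^{-m}A_m^*A_m$. Then $D$ is compact and positive, with kernel $H^\perp$. The hypothesis gives $(A_m\otimes A_{m'})P_1=P_2(A_m\otimes A_{m'})$. Together with the adjoint identity, this shows that $P$ commutes with $D\otimes D$.

Let $v,v'\in H$ be eigenvectors of $D$ with eigenvalues $\kappa,\kappa'$. Then $P_{v,v'}$ maps the $\alpha$-eigenspace of $D$ into the $(\alpha\kappa/\kappa')$-eigenspace. If $\kappa>\kappa'$, each eigenvector of $D$ is killed by a power of $P_{v,v'}$, and so $P_{v,v'}=0$ by normality. Taking adjoints, the same holds if $\kappa<\kappa'$. Hence all slices preserve the eigenspaces of $D|_H$, which are finite dimensional. So $H$ has an orthonormal basis $(u_r)$ of common eigenvectors of the slices, and $P$ preserves each space $u_r\otimes H$. Symmetrically, $H$ has an orthonormal basis $(v_s)$ such that $P$ preserves each space $H\otimes v_s$. The functions $u_r\otimes v_s$ form the required basis.
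\end{proof}

\begin{proposition}\label{P:bundle}
If $(P_k)$ fails, then for a suitable ultrafilter there is a weakly mixing bundle $M$ over an ergodic system with $L(M)\ne0$.
\end{proposition}

\begin{proof}
Take $V,\CB,\CC$ from Proposition~\ref{P:conf}. Realize $V$ as a compact metric space and $\CB$ as a system $(B,\beta)$, with conditional measures $\mu_b$ on $V$. A countable generating family of $\CC$ defines a $\sigma$-algebra $\CC_b$ on $(V\times V,\mu_b\times\mu_b)$. For almost every $b$, it is independent of each coordinate.

Let $u\otimes v\in L^2(\CC_b)$ be non-zero. The conditional expectation of $|u\otimes v|^2$ on either coordinate is constant, so $|u|$ and $|v|$ are constant. Hence the lines in $L^2(\CC_b)$ spanned by product functions form an abelian group $M_b$ under multiplication. The functions $u\int v$ and $v\int u$ are constant as well, so a non-constant $u\otimes v$ has integral zero. Thus distinct lines in $M_b$ are orthogonal, and $M_b$ is countable.

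The conditions defining $M_b$ are Borel in the measurable field of Hilbert spaces $L^2(\mu_b\times\mu_b)$, and $G$ preserves them. So these groups form a bundle $M$, which we write additively. Each section $\xi$ is represented by a unimodular function $\chi$ on $W$, and
\begin{equation}\label{E:ind}
|\E(\chi|\CB)|=\mathbf 1_{\{\xi=0\}}.
\end{equation}
Since $W$ is weakly mixing over $\CB$, equation \eqref{E:ind} gives \eqref{E:wm}. So $M$ is weakly mixing.

To $(n,b)$ associate the law of $(T_1^{n_1}x,\dots,T_k^{n_k}x)$ for $x\sim\mu_b$. Let $\lambda_\omega$, $\omega\in\Omega(B)$, be the limit of this measure-valued map. It is a coupling of $\mu_{z_1},\dots,\mu_{z_k}$. For bounded functions $f_i$ on $W$,
\begin{equation}\label{E:fiber}
\text{the limit of }\E\Big(\prod_{i=1}^kT_i^{n_i}f_i\,\Big|\,\CB\Big)\text{ is }\int f_1\otimes\dots\otimes f_k\,d(\lambda_\omega\times\lambda_\omega).
\end{equation}
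This is clear for continuous functions, and follows in general by approximation in $L^1$.

Apply Lemma~\ref{L:move}(i) to a countable dense family of continuous functions. For the factor $\CB$, it shows that any $k-1$ coordinates of $\lambda_\omega$ are independent, for almost every $\omega$. For the factor $\CC$, it shows that the conditional expectations $P_i$ on $\CC_{z_i}$ satisfy the hypothesis of Lemma~\ref{L:Hilb}. By Proposition~\ref{P:conf}(ii), that lemma applies for a set of $\omega$ of positive measure.

Countably many sections cover $M$. So there are sections $\xi_i$, represented by functions $\chi_i$, such that with positive probability $\xi_1(z_1)\ne0$ and the integral in \eqref{E:fiber} for $\chi_1,\dots,\chi_k$ is non-zero. By \eqref{E:ind},
$$
\limsup_{N\to\infty}\,(\nu_N\times\beta)\Big\{\sum_{i=1}^kT_i^{n_i}\xi_i=0,\ T_1^{n_1}\xi_1\ne0\Big\}>0.
$$
By Fatou's lemma, the same holds for a set of ergodic components of $\beta$ of positive measure. Also, \eqref{E:wm} holds on almost every component. Choose a component with both properties, and an ultrafilter along which the above probability has a positive limit.
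\end{proof}

\section{Linear relations in bundles}\label{S:lin}

By Proposition~\ref{P:bundle}, the next result completes the induction, and with it the proof of Theorem~\ref{T:rel}.

\begin{proposition}\label{P:norel}
If $M$ is a weakly mixing bundle over an ergodic system $B$, then $L(M)=0$.
\end{proposition}

We argue by contradiction, and assume throughout the section that $L(M)\ne0$. This assumption survives when $B$ is replaced by an ergodic extension.

\subsection{Step 4} (A generic section)

\begin{lemma}\label{L:graph}
Let $M'$ be a weakly mixing bundle over any system. An element of $L(M')$ with one zero entry is zero.
\end{lemma}

\begin{proof}
The dual groups of the fibers of $M'$, with their Haar measures, form an extension of the base. Each section $\xi$ defines a function $\chi_\xi$ on it, whose conditional expectation on the base is $\mathbf 1_{\{\xi=0\}}$. By \eqref{E:wm}, the base is a closed factor. Fix $j\ne l$. Apply $(P_{k-1})$ to the functions $\chi_{\xi_i}$, $i\ne j$, with the $l$-th one multiplied by $\mathbf 1_{\{\xi_l\ne0\}}$. It says that the probability of $\{\sum_{i\ne j}T_i^{n_i}\xi_i=0,\ T_l^{n_l}\xi_l\ne0\}$ tends to $0$, which is the claim.
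\end{proof}

A \emph{chain} over $B$ is a tuple $(\omega_1,\dots,\omega_{k-1})$ of points of $\Omega(B)$ with $z_{j+1}\omega_j=z_{j+1}\omega_{j+1}$ for $j\le k-2$. We give the set of chains the measure obtained by successive relatively independent joinings. The \emph{ends} of a chain are $s:=z_1\omega_1$ and $t:=z_k\omega_{k-1}$. The projections on the factors $\CI(T_j,T_{j+1})$ commute, and by ergodicity their product is the integral. So \eqref{E:pair} shows that $s$ and $t$ are independent.

A \emph{thread} over a chain is a tuple of elements $\eta^j\in L(M)_{\omega_j}$ with $\eta^j_{j+1}=\eta^{j+1}_{j+1}$. It goes \emph{from} $\eta^1_1\in M_s$ \emph{to} $\eta^{k-1}_k\in M_t$. Lemma~\ref{L:graph} for the bundle $M/S$ shows:
\begin{equation}\label{E:thread}
\text{if one entry of a thread lies in a closed sub-bundle }S\text{, then all entries do.}
\end{equation}
Taking $S=0$, we see that a thread is determined by any one of its entries.

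Fix sections such that the event $E(\xi_1,\dots,\xi_k)\cap\{\xi_1(z_1)\ne0\}$ has positive probability. Call a chain \emph{good} if all $\omega_j$ lie in this event. At almost every point of an event, its conditional probability given $z_{j+1}$ is positive. So good chains have positive probability. A good chain carries a thread from $\xi_1(s)\ne0$ to $\xi_k(t)$.

A chain over an ergodic extension $B'$ of $B$ is called good if its projection is good. Let $w_{B'}(s,t)$ be the conditional probability of this event given the ends, and let
$$
\rho:=\sup_{B'}\norm{w_{B'}}_\infty\in(0,1].
$$
Replace $B$ by an ergodic extension with $\norm{w_B}_\infty>\rho/2$. Then $w_B$ has average greater than $\rho/2$ on some rectangle. Hence there are sets $U,U'\subset B$ of positive measure such that
$$
\int_{U'}w_B(s,t)\,d\beta(t)>\frac\rho2\,\beta(U'),\qquad s\in U.
$$
We keep the names $U,U'$ for their preimages in extensions. By \eqref{E:base}, applied at each link of the chain, the same inequality holds for $w_{B'}$, for every ergodic extension $B'$. Since $w_{B'}\le\rho$, we conclude that in every ergodic extension
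\begin{equation}\label{E:half}
\beta'\{t\in U'\colon w_{B'}(s,t)>0\}>\tfrac12\,\beta'(U')\quad\text{for almost every }s\in U.
\end{equation}

Choose $g(b)\in G$ measurably so that $T^{g(b)}b\in U$, with $g(b)=0$ on $U$. Let $\xi(b):=(T^{g(b)}\xi_1)(b)$, and let $M_0$ be the sub-bundle generated by $\xi$. By \eqref{E:thread}, a thread that starts in $\ol{M_0}$ stays there. We therefore replace $M$ by $\ol{M_0}$, and redefine $\xi_k$ to be $0$ where it leaves $\ol{M_0}$. Now $M_0$ is dense in $M$. Every good chain with $s\in U$ still carries a thread from $\xi(s)$ to $\xi_k(t)$, so $L(M)\ne0$ still holds.

\begin{lemma}\label{L:generic}
Over any ergodic extension of $B$, a sub-bundle $S\subset M$ that contains $\xi(b)$ for a set of $b$ of positive measure is dense.
\end{lemma}

\begin{proof}
By invariance, $S$ contains $\xi$ over a subset of $U$ of positive measure. Let $U''$ be the set of $t\in U'$ with $\xi_k(t)\in\ol S$. Consider the set in \eqref{E:half}, for a typical $s\in U$. By \eqref{E:thread}, it is contained in $U''$ if $\xi(s)\in\ol S$, and in $U'\setminus U''$ otherwise. The first case occurs, so $U''$ fills more than half of $U'$, and the second case cannot occur. Hence $\ol S\supset M_0$. So $M/\ol S$ is both distal and weakly mixing, and $\ol S=M$.
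\end{proof}

\subsection{Step 5} (Reduction to an abelian cocycle)
A \emph{partial morphism} between weakly mixing bundles is a morphism defined on a dense sub-bundle. By Lemma~\ref{L:tors}(iii), two of them that agree on a dense sub-bundle agree wherever both are defined, and so have a common extension. We identify them, and evaluate using the representative with the largest domain.

By Lemma~\ref{L:tors}(i), finite intersections and preimages of dense sub-bundles are dense. So partial morphisms can be added, composed, and pulled back. An injective one with dense image is invertible. By Lemma~\ref{L:generic}, partial morphisms $\gamma,\gamma'$ out of $M$, over an ergodic extension of $B$, satisfy
\begin{equation}\label{E:rigid}
\gamma\xi=\gamma'\xi\text{ on a set of positive measure}\quad\Longrightarrow\quad\gamma=\gamma'.
\end{equation}

\begin{lemma}\label{L:transport}
Let $B'$ be an ergodic extension of $B$, and let $\Gamma$ be a countable set of partial endomorphisms of $M$ over $B'$. Let $J$ be a self-joining of $B'$, with coordinates $s_1,s_2$. Then there are an extension $\Xi$ of $J$, an event $E\subset\Xi$, and an injective morphism $\sigma$ from a sub-bundle of $s_1^*M$ to $s_2^*M$ over $\Xi$, such that:
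\begin{enumerate}[(i)]
\item $E$ has positive conditional probability over $J$-almost every point of $U\times U$, and $\sigma\xi(s_1)=\xi(s_2)$ on $E$;
\item on almost every ergodic component of $\Xi$ that charges $E$, the map $\sigma$ is an invertible partial morphism, and $\sigma\circ s_1^*\gamma=s_2^*\gamma\circ\sigma$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
To define $\Xi$, choose $t\in B'$ independently of $(s_1,s_2)$. Then choose, conditionally independently, a chain with ends $(s_1,t)$ and a chain with ends $(s_2,t)$. Let $\sigma\eta_1=\eta_2$ if these chains carry threads from $\eta_1$ and from $\eta_2$ to the same element of $M_t$. By \eqref{E:thread}, this defines an injective morphism on a sub-bundle.

Let $E$ be the event that $s_1,s_2\in U$ and both chains are good. For $s_1,s_2\in U$, its conditional probability is $\int w_{B'}(s_1,t)w_{B'}(s_2,t)\,d\beta'(t)$, which is positive by \eqref{E:half}. This proves (i).

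Almost every ergodic component of $\Xi$ is an extension of $B'$ through $s_1$ and through $s_2$. If it charges $E$, then the domain and the image of $\sigma$ are dense, by Lemma~\ref{L:generic}. Let $\gamma\in\Gamma$ have domain $S$. Consider those $\eta_1$ in the domain of $\sigma$ for which all entries of both threads lie in $S$. They form the kernel of a morphism into a finite sum of pull-backs of $M/S$, hence a dense sub-bundle. For such $\eta_1$, applying $\gamma$ to every entry again gives two threads with a common end. So $\sigma\gamma\eta_1=\gamma\sigma\eta_1$, which proves (ii).
\end{proof}

Let $\Gamma$ be a countable abelian group, written multiplicatively. A \emph{cocycle} is a family of measurable maps $\phi_g\colon B\to\Gamma$ with $\phi_{g+h}=\phi_g\cdot T^g\phi_h$. For a countable $\Gamma$-module $Q$, let $Q_\phi$ be the bundle $B\times Q$ with $T^g(b,q):=(T^gb,\phi_g(b)^{-1}q)$. A constant section $q$ then satisfies $(T^gq)(b)=\phi_g(b)q$. Cohomologous cocycles give isomorphic bundles.

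\begin{proposition}\label{P:cocycle}
After replacing $B$ by an ergodic extension, $M_0$ embeds in a bundle $Q_\phi$ whose cocycle satisfies
\begin{equation}\label{E:tight}
\lim_{H\to\infty}\E_{g\in[H]^d}\,(\beta\times\beta)\{(b,b')\colon\phi_g(b)=\phi_g(b')\}>0.
\end{equation}
\end{proposition}

\begin{proof}
Consider pairs $(B',\Gamma)$, where $B'$ is an ergodic extension of $B$ and $\Gamma$ is a countable abelian group of invertible partial endomorphisms of $M$ over $B'$. For $g\in G$, let $D_g$ be the set of $b\in U\cap T^{-g}U$ for which no $\gamma\in\Gamma$ satisfies $T^g\xi(b)=\gamma\xi(b)$.

Suppose that some $D_g$ has positive measure. Apply Lemma~\ref{L:transport} to the joining with $s_2=T^gs_1$. Choose an ergodic component $B''$ as in part (ii) that charges $E\cap\{s_1\in D_g\}$, and view it as an extension of $B'$ through $s_1$. The map $T^{-g}\colon s_2^*M\to s_1^*M$ is an isomorphism of bundles that intertwines $s_2^*\gamma$ and $s_1^*\gamma$. So $\gamma_0:=T^{-g}\circ\sigma$ is an invertible partial endomorphism over $B''$ that commutes with $\Gamma$, and $\gamma_0\xi=T^g\xi$ on $E$. Passing to $(B'',\langle\Gamma,\gamma_0\rangle)$ strictly decreases the measure of $D_g$ and increases the measure of no $D_h$.

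Start from the trivial group and iterate, taking inverse limits and unions at limit ordinals. A strictly decreasing transfinite sequence of reals is countable. So at some countable ordinal all $D_g$ are null. Call the resulting pair $(B,\Gamma)$.

By the definition of $\xi$ outside $U$, for every $g$ and almost every $b\in B$ there is now $\phi_g(b)\in\Gamma$ with
$$
T^g\xi(b)=\phi_g(b)\,\xi(b).
$$
It is unique by \eqref{E:rigid}, and equivariance of the elements of $\Gamma$ shows that $\phi$ is a cocycle. Let $Q$ be the ring of partial endomorphisms generated by $\Gamma$. It is countable. For finitely supported integer coefficients $c_g$, equation \eqref{E:rigid} shows that almost everywhere
$$
\sum_gc_gT^g\xi(b)=0\iff\sum_gc_g\phi_g(b)=0\text{ in }Q.
$$
Hence sending $T^g\xi$ to $T^g1$ defines an embedding $M_0\to Q_\phi$.

For \eqref{E:tight}, apply Lemma~\ref{L:transport} to the product joining. Then $E$ has probability $p>0$. On $E\cap T^{-g}E$, the map $\sigma$ sends $\xi(s_1)$ to $\xi(s_2)$ and $T^g\xi(s_1)$ to $T^g\xi(s_2)$. Suppose that, in a typical ergodic component, $\phi_g(s_1)=\gamma_1$ and $\phi_g(s_2)=\gamma_2$ on a part of this set of positive measure. There $\sigma\gamma_1\xi=\gamma_2\sigma\xi$. By \eqref{E:rigid} and Lemma~\ref{L:transport}(ii), we get $\sigma\gamma_1=\gamma_2\sigma=\sigma\gamma_2$, and so $\gamma_1=\gamma_2$. Thus $\phi_g(s_1)=\phi_g(s_2)$ on $E\cap T^{-g}E$. By the mean ergodic theorem, the limit in \eqref{E:tight} exists and is at least $p^2$.
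\end{proof}

\subsection{Step 6} (Reduction to a finitely generated group)

\begin{lemma}\label{L:fg}
Let $\phi$ be a cocycle over an ergodic system, with values in a countable abelian group $\Gamma$. If \eqref{E:tight} holds, then $\phi$ is cohomologous to a cocycle with values in a finitely generated subgroup.
\end{lemma}

\begin{proof}
By the mean ergodic theorem, the limit
$$
\Phi(b,b',\gamma):=\lim_{H\to\infty}\E_{g\in[H]^d}\,\mathbf 1_{\{\gamma\phi_g(b)=\phi_g(b')\}}
$$
exists in $L^2(B\times B\times\Gamma)$. It is invariant under $(b,b',\gamma)\mapsto(T^gb,T^gb',\gamma\phi_g(b)\phi_g(b')^{-1})$. We have $\Phi\ge0$, $\sum_\gamma\Phi\le1$, and $\Phi(b,b',\gamma)=\Phi(b',b,\gamma^{-1})$. By \eqref{E:tight}, $\Phi\ne0$.

For $\chi\in\widehat\Gamma$, let $K_\chi$ be the operator on $L^2(\beta)$ with kernel $\sum_\gamma\Phi(b,b',\gamma)\chi(\gamma)$. It is compact, self-adjoint, and norm continuous in $\chi$. By the invariance of $\Phi$, it commutes with the unitary representation
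$$
\pi_\chi(g)f:=\ol{\chi(\phi_g)}\cdot T^gf,
$$
which is strongly continuous in $\chi$. For the trivial character, ergodicity gives $K_11=\kappa\cdot1$ with $\kappa>0$.

Let $\Pi_\chi$ be the spectral projection of $K_\chi$ for a small interval around $\kappa$. For $\chi$ near $1$, it has finite rank and is norm continuous in $\chi$. Hence the self-adjoint operator
$$
(I-\Pi_\chi)+\sum_{i=1}^d(I-\pi_\chi(\be_i))^*(I-\pi_\chi(\be_i))\,\Pi_\chi
$$
is norm continuous in $\chi$, and it commutes with $\pi_\chi$. For $\chi=1$, ergodicity shows that $0$ is a simple isolated eigenvalue, with eigenfunction $1$. So for $\chi$ near $1$ it has a simple eigenvalue near $0$, with a unit eigenfunction $F_\chi$ that tends to $1$ as $\chi\to1$. By simplicity, $\pi_\chi(g)F_\chi=\theta_\chi(g)F_\chi$ for a character $\theta_\chi$ of $G$. By ergodicity, $|F_\chi|=1$.

Choose a neighborhood of $1$ in $\widehat\Gamma$ on which $\norm{F_\chi-1}_2<1/4$ and $|\theta_\chi(\be_i)-1|<1$ for all $i$. It contains the annihilator $\Gamma_0^\perp$ of a finitely generated subgroup $\Gamma_0$. For $\chi,\chi'\in\Gamma_0^\perp$, the eigenfunctions $F_\chi F_{\chi'}$ and $F_{\chi\chi'}$ of $\pi_{\chi\chi'}$ are not orthogonal. So $\chi\mapsto\theta_\chi(\be_i)$ is a homomorphism on $\Gamma_0^\perp$. Its values are at distance less than $1$ from $1$, so it is trivial. Therefore $\chi(\phi_g)=T^gF_\chi\cdot\ol{F_\chi}$, and the integral of this function has real part at least $7/8$. Averaging over $\chi\in\Gamma_0^\perp$ gives
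$$
\beta\{\phi_g\in\Gamma_0\}\ge7/8,\qquad g\in G.
$$

On $B\times\Gamma/\Gamma_0$, let $\Psi(b,\gamma)$ be the limit of $\E_{g\in[H]^d}\mathbf 1_{\{\gamma\phi_g(b)\in\Gamma_0\}}$. The set $\{\Psi>1/2\}$ has positive measure and is invariant under $(b,\gamma)\mapsto(T^gb,\gamma\phi_g(b))$. It has at most one point over each $b$, because $\sum_\gamma\Psi\le1$. By ergodicity it is the graph of a function on $B$. Lift this function to $\psi\colon B\to\Gamma$. Then $\psi\,\phi_g\,(T^g\psi)^{-1}\in\Gamma_0$ for all $g$.
\end{proof}

\subsection{Step 7} (Proof of Proposition~\ref{P:norel})
We need a standard consequence of the product formula.

\begin{lemma}\label{L:val}
Let $\K$ be a finitely generated field and $\Gamma\subset\K^\times$ a finitely generated group. There is a finite set of absolute values $|\cdot|_v$ on $\K$ such that, for every $A>0$, only finitely many $\gamma\in\Gamma$ satisfy $|\gamma|_v\le A$ for all $v$.
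\end{lemma}

\begin{proof}
Let $t_1,\dots,t_r$ be a transcendence basis over the prime field $\F$. Let $\K_0$ be the algebraic closure of $\F$ in $\K$, which is a finite field or a number field. For each $j$, view $\K$ as a function field in one variable over $\F(t_i\colon i\ne j)$, and include the finitely many of its places that are non-trivial on $\Gamma$.

Principal divisors have degree zero. So upper bounds at these places leave finitely many possibilities for the divisor of $\gamma$, for each $j$. An element with trivial divisor for every $j$ is algebraic over every $\F(t_i\colon i\ne j)$, and so lies in $\K_0$ by the exchange property. Hence $\gamma$ lies in finitely many cosets $\gamma_0(\Gamma\cap\K_0)$.

If $\K_0$ is finite, we are done. Otherwise, take the archimedean places of $\K_0$ and the finitely many other places that are non-trivial on $\Gamma\cap\K_0$, and include an extension of each to $\K$. Then $\gamma/\gamma_0\in\K_0$ has bounded height, and Northcott's theorem leaves finitely many possibilities.
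\end{proof}

Call a bundle $M'$ \emph{tame} if $L(M')$ is distal. By Lemma~\ref{L:tors}(i) and \eqref{E:exact}, distal bundles are tame, and so are sub-bundles, extensions, and countable increasing unions of tame bundles.

\begin{proposition}\label{P:tame}
Let $\phi$ be a cocycle over an ergodic system, with values in a finitely generated abelian group $\Gamma$. Then $Q_\phi$ is tame for every countable $\Gamma$-module $Q$.
\end{proposition}

\begin{proof}
The ring $\Z[\Gamma]$ is Noetherian. So $Q$ is an increasing union of modules that have finite filtrations with quotients $\Z[\Gamma]/\mathfrak p$, with $\mathfrak p$ prime. We can therefore assume that $Q=\Z[\Gamma]/\mathfrak p$. Let $\K$ be its field of fractions, and replace $\Gamma$ by its image in $\K^\times$. We assume that $L(Q_\phi)\ne0$ and show that $Q_\phi$ is distal.

Constant sections cover $Q_\phi$. So there are a non-empty set $I\subset[k]$ and non-zero elements $q_i\in Q$, $i\in I$, such that the set
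$$
\mathcal R:=\Big\{(n,b)\colon\sum_{i\in I}\phi_{n_i\be_i}(b)\,q_i=0\Big\}
$$
has positive limit probability. Clearly $|I|\ge2$.

Fix an absolute value on $\K$ and let $\psi_g:=\log|\phi_g|$. We claim that
\begin{equation}\label{E:upper}
\lim_{A\to\infty}\Lim_n\,\beta\Big\{b\colon(n,b)\in\mathcal R,\ \max_{i\in I}\psi_{n_i\be_i}(b)>A\Big\}=0.
\end{equation}
By the triangle inequality, there is a constant $C$ with the following property: at each point of $\mathcal R$, for two distinct $i,j\in I$, both $\psi_{n_i\be_i}$ and $\psi_{n_j\be_j}$ are within $C$ of the maximum. We bound the contribution of a fixed pair $i,j$. By the cocycle identity, it is at most
$$
\Lim_n\,\beta\{|\psi_{n_i\be_i-n_j\be_j}|\le C\},
$$
so we can assume that this number is positive.

Let $G':=\langle\be_i,\be_j\rangle$ act on $B\times\R$ by $(b,y)\mapsto(T^hb,y+\psi_h(b))$. Apply the mean ergodic theorem to the indicators of $B\times[0,1]$ and $B\times[-C,C+1]$. We get a non-zero invariant function in $L^2$, and hence an invariant set of finite positive measure. Let $u(b)$ be the smallest median of its fiber over $b$. Then $\psi_h=T^hu-u$ for all $h\in G'$, on a $G'$-invariant set $B_0$ of positive measure. On $T^{-g}B_0$, the function $T^gu-\psi_g$ solves the same equations. By ergodicity these sets cover $B$, so the equations have a measurable solution on all of $B$. Hence the laws of $\psi_h$, $h\in G'$, form a tight family. So the contribution of the pair $i,j$ tends to $0$ as $A\to\infty$, which proves \eqref{E:upper}.

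Since $|I|\ge2$, we can choose $i\in I$ with $i\le d$. Apply \eqref{E:upper} to the absolute values of Lemma~\ref{L:val}. With positive limit probability, $\phi_{n_i\be_i}(b)$ lies in a fixed finite set. So $\Lim_n\beta\{T_i^{n_i}1=\gamma\}>0$ for some $\gamma\in\Gamma$. By the mean ergodic theorem in $L^2(Q_\phi)$, the section $1$ lies in $\Fin_i(Q_\phi)$ over a set of positive measure. Multiplication by an element of $Q$ is a morphism, so it preserves $\Fin_i(Q_\phi)$. Thus $\Fin_i(Q_\phi)$ contains the whole fiber over this set, and by ergodicity it equals $Q_\phi$. So $Q_\phi$ is distal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:norel}]
By Proposition~\ref{P:cocycle}, Lemma~\ref{L:fg}, and Proposition~\ref{P:tame}, the bundle $M_0$ is tame over an ergodic extension of $B$. Since $M/M_0$ is distal, $M$ is tame as well. So $L(M)$ is distal. It is also weakly mixing, by Lemma~\ref{L:tors}(ii). Hence $L(M)=0$, contrary to our assumption.
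\end{proof}

\section{Joint ergodicity of general sequences}

Let $T_1,\dots,T_\ell$ be commuting and ergodic. The eigenvalues of each $T_j$ are simple, so its eigenfunctions are eigenfunctions of all the others. Thus the transformations have a common Kronecker factor $\CK$.

Let $k:=2\ell$ and $T_{\ell+j}:=T_j$. Let $\nu_N$ be the law of $(a_1(n),\dots,a_\ell(n),a_1(n'),\dots,a_\ell(n'))$ for independent $n,n'\in[N]$, and let $\Lambda$ and $\lambda$ correspond to this scheme. If $A_N(f_1,\dots,f_\ell)$ denotes the average \eqref{E:avg}, then along the ultrafilter
\begin{equation}\label{E:norm}
\Lambda(f_1,\dots,f_{2\ell})=\lim_N\int A_N(f_1,\dots,f_\ell)\,A_N(f_{\ell+1},\dots,f_{2\ell})\,d\mu.
\end{equation}

\subsection{Proof of Theorem~\ref{T:main}}
Clearly (i) implies (ii). To get (iii) from (ii), use the rotation by $(t_1,\dots,t_\ell)$ on the closed subgroup of $\T^\ell$ that it generates, with $f_j(x):=e(x_j)$.

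Assume (iii), so that $(\nu_N)$ is equidistributed. It suffices to show that $\lambda=\mu^k$ for every ultrafilter. Indeed, \eqref{E:norm} then gives $\norm{A_N(f_1,\dots,f_\ell)}_2\to0$ whenever some $f_j$ has integral zero, and (i) follows by multilinearity.

Testing on eigenfunctions shows that $\lambda$ is the product measure on $\CK^{\otimes k}$. This property of a factor passes to increasing joins. So there is a maximal factor $\CY\supset\CK$ such that $\lambda$ is the product measure on $\CY^{\otimes k}$. Suppose that $\CY$ is not the whole $\sigma$-algebra.

There is a factor $\CY'\supsetneq\CY$ that, for each $T_i$, is either compact or weakly mixing over $\CY$. To find it, start with the whole $\sigma$-algebra and consider the $T_i$ in turn. If the current factor is not weakly mixing over $\CY$ for $T_i$, replace it by its largest subfactor that is compact over $\CY$ for $T_i$. By (F1) and (F4), the result is as required. Let $I\subset[k]$ be the set of indices for which $\CY'$ is compact over $\CY$, and let $f_1,\dots,f_k\in L^\infty(\CY')$.

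We claim that $\Lambda(f_1,\dots,f_k)=0$ if $\E(f_j|\CY)=0$ for some $j\notin I$. By (F5) and approximation, we can assume the following for $i\in I$: the functions $T_i^mf_i$, $m\in\Z$, are combinations of finitely many fixed bounded functions, with uniformly bounded $\CY$-measurable coefficients. Then $|\Lambda(f_1,\dots,f_k)|$ is at most a finite sum of terms of the form
$$
C\cdot\Lim_n\Big\|\E\Big(f_0\prod_{i\notin I}T_i^{n_i}f_i\,\Big|\,\CY\Big)\Big\|_2,\qquad f_0\in L^\infty(\CY').
$$
These vanish by Theorem~\ref{T:rel}, applied to $\CY'$ with the transformations $T_i$, $i\notin I$. This proves the claim.

So we can replace $f_i$ by $\E(f_i|\CY)$ for every $i\notin I$. It remains to consider $\lambda$ on the $\sigma$-algebra that has $\CY'$ in the coordinates in $I$ and $\CY$ in the others. Start from $\CY^{\otimes k}$ and enlarge the coordinates $i\in I$ one at a time. At each step, apply Lemma~\ref{L:Berg} to $T_i$, with $W$ consisting of the other coordinates. It shows that $\lambda$ remains the product measure. Hence $\lambda$ is the product measure on $(\CY')^{\otimes k}$, which contradicts the maximality of $\CY$. \qed

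\subsection{Proof of Corollary~\ref{C:rec}}
Apply Theorem~\ref{T:main} to the ergodic components of $\mu$ and use bounded convergence. The limit in the second assertion is then $\int\E(\mathbf 1_A|\CI(T))^{\ell+1}\,d\mu$, which is at least $\mu(A)^{\ell+1}$ by Jensen's inequality. \qed

\subsection{Proof of Theorem~\ref{T:local}}
Both conditions are clearly necessary. For the converse, we show by induction on $m\in\{0,\dots,\ell\}$ that $A_N(f_1,\dots,f_\ell)\to\prod_j\int f_j\,d\mu$ in $L^2(\mu)$ whenever $f_{m+1},\dots,f_\ell$ are $\CK$-measurable. For $m=0$ this follows from (i) by approximation.

Suppose that it holds for $m-1$. In $(X^k,\lambda)$, let $\CW$ be generated by the copies of $\CK$ in the coordinates $m+1,\dots,\ell$, together with the full $\sigma$-algebras of the coordinates below $m$ and above $\ell$. By \eqref{E:norm} and the induction hypothesis, the copy of $\CK$ in coordinate $m$ is independent of $\CW$. The factor $\cD(T_m)$ is reached from $\CK$ by a tower of compact extensions for $T_m$. So by Lemma~\ref{L:Berg}, its copy in coordinate $m$ is also independent of $\CW$.

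Let $f_{m+1},\dots,f_\ell$ be $\CK$-measurable. If $f_m\in L^\infty(\cD(T_m))$ has integral zero, then $\Lambda(f_1,\dots,f_\ell,\ol{f_1},\dots,\ol{f_\ell})=0$ for every ultrafilter, so $A_N(f_1,\dots,f_\ell)\to0$. If $\E(f_m|\cD(T_m))=0$, the same holds by (ii) and approximation. If $f_m$ is constant, the induction hypothesis applies. Every bounded $f_m$ is a sum of functions of these three kinds, so the induction is complete. \qed

\end{document}
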